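\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Dav}{\mathsf{D}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\ex}{\operatorname{ex}}

\title{\Large Order-Optimal Bounds for the Davenport Constant\\ and the Cross Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Davenport constant $\Dav(C_n^r)$ is the least number of vectors in $(\mathbb{Z}/n\mathbb{Z})^r$ that guarantees a nonempty subsequence with sum zero. It is conjectured to equal $r(n-1)+1$, but even its order of magnitude has been open: the classical upper bound from 1969 is about $rn\ln n$. We settle the order of magnitude by proving that $\Dav(C_n^r)<3.21\,rn$ for all $n$ and $r$. For almost all $n$ we obtain the asymptotic formula $(1+o(1))rn$, uniformly in $r$. We also study the cross number, which is the density version of the problem: each element is weighted by the reciprocal of its order. We prove that the cross number of $C_n^r$ is $\Theta(r\omega(n))$, where $\omega(n)$ counts the prime factors of $n$. For cyclic groups we prove the cross number conjecture up to an absolute additive constant, and exactly whenever at most three prime factors of $n$ lie below a certain absolute constant. Our approach for cyclic groups adapts the fold operation, which Mishra used to find the optimal density bound for pinwheel covering, to coverings of a character group.
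\end{abstract}

\section{Introduction.}

Zero-sum problems ask how large a collection of elements of a finite abelian group must be before some of them add up to zero. They arise in the factorization theory of number fields \cite{GHK}, in the search for regular subgraphs \cite{AFK}, and in the proof that there are infinitely many Carmichael numbers \cite{AGP}.

A \emph{sequence} over a finite abelian group $G$ is a finite multiset of its elements. It is \emph{zero-sum free} if no nonempty subsequence has sum $0$. The \emph{Davenport constant} $\Dav(G)$ is one more than the greatest length of a zero-sum free sequence. Write $C_n$ for the cyclic group of order $n$. Every group of exponent $n$ and rank at most $r$ embeds in $C_n^r$, which makes $C_n^r$ the central case.

\begin{fact}\label{fact:dav}
$\Dav(C_n^r)\ge r(n-1)+1$.
\end{fact}

An element of small order brings a sequence closer to a zero-sum than an element of large order. This suggests measuring a sequence $S$ by its \emph{density} $\rho(S)=\sum_{g\in S}1/\ord(g)$. The greatest density of a zero-sum free sequence is the (little) \emph{cross number} $\kk(G)$. Write $q\,\|\,n$ when $q>1$ is the full power of a prime in $n$, let $\omega(n)$ be the number of such $q$, and put
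\[
\kappa(n)=\sum_{q\|n}\Big(1-\frac1q\Big),\qquad\text{so that}\qquad \frac{\omega(n)}2\le\kappa(n)\le\omega(n).
\]

\begin{fact}\label{fact:cross}
$\kk(C_n^r)\ge r\kappa(n)$.
\end{fact}

Both facts are classical, and we recall their proofs in Appendix \ref{app:facts}. Both are conjectured to be equalities. For Fact \ref{fact:dav}, see Alon, Friedland and Kalai \cite{AFK} and the survey \cite{GG}. For Fact \ref{fact:cross}, this is a form of the cross number conjecture, which goes back to Krause and Zahlten \cite{KZ}. To our knowledge, neither equality was previously known to hold up to an absolute constant factor.

\subsection{Related Work.}

Olson \cite{Olson} proved equality in Fact \ref{fact:dav} when $n$ is a prime power and when $r\le2$. For general $n$ and $r$, van Emde Boas and Kruyswijk \cite{EBK} proved that
\[
\Dav(C_n^r)\le n\big(1+(r-1)\ln n\big);
\]
see also \cite{Meshulam,AGP}. The logarithm can be removed at the price of a factor exponential in $r$. In particular, Alon and Dubiner proved the following.

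\begin{theorem}[\cite{AD}]\label{thm:AD}
There are positive integers $\alpha_r$ with $\ln\alpha_r=O(r\log 2r)$ such that, for every $m$, any $\alpha_r m$ elements of $C_m^r$ include $m$ elements with sum zero.
\end{theorem}

Chintamani et al.\ \cite{CMGPT} gave the bound $r^{\omega(n)}(n-1)+1$. Girard \cite{Girard18} used Theorem \ref{thm:AD} to show that $\Dav(C_n^r)\sim rn$ for each fixed $r$. For $r=3$, a bound below $4n$ has recently been announced \cite{Grinsztajn}, and this is sharper than our bound in that rank.

Equality in Fact \ref{fact:cross} holds when $n$ is a prime power \cite{Ger}. It is also known for cyclic groups under conditions that limit the number of prime factors of $n$ or require them to be sparse \cite{KZ,GS,He}. Girard \cite{Girard09} proved that $\kk(C_n)\le2\omega(n)$, and that $\kk(C_n^r)\le c_r\omega(n)$ with $c_r$ at least exponential in $r$. The bound $\kk(G)\le\ln|G|$ holds for every group \cite{GHK}.

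Our starting point for cyclic groups is a result in periodic scheduling. In pinwheel covering, every day must be assigned to a job, and a job of period $a$ may be used at most once in any $a$ consecutive days. Mishra \cite{Mishra} proved that every instance whose reciprocal periods sum to at least $\sum_{i\ge0}1/(2^i+1)$ is schedulable, and that this is optimal. Kawamura and Kobayashi \cite{KK} obtained the same bound independently. Mishra's main tool is a \emph{fold operation}, which originates in the packing setting \cite{GSW,Kawamura}. It merges the jobs of largest period into fewer jobs, preserves unschedulability, and loses only a controlled amount of density.

We also use two classical tools of zero-sum theory, whose use in this subject is not our idea. The first is Olson's observation \cite{Olson} that the augmentation ideal of a $p$-group is nilpotent in characteristic $p$. The second is the method of covering a character group by cosets \cite{EBK,GS,GHK}.

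\subsection{Contributions.}

We obtain the following results.

\begin{enumerate}
\item We prove that $\Dav(C_n^r)<3.21\,rn$ for all $n$ and $r$ (Theorem \ref{thm:dav}). Hence $\Dav(C_n^r)=\Theta(rn)$ for $n\ge2$, with absolute constants. The constant $3.21$ improves to $1+o(1)$ for almost all $n$, uniformly in $r$, and for all $n$ in the range $r\log 2r=o(\log n)$ (Corollary \ref{cor:asym}).
\item We prove that $\kk(C_n^r)\le6.1\,r\omega(n)$ (Theorem \ref{thm:cross}). Hence $\kk(C_n^r)=\Theta(r\omega(n))$.
\item We prove that there is an absolute constant $C$ with $\kk(C_n)\le\kappa(n)+C$ for all $n$. Moreover, $\kk(C_n)=\kappa(n)$ whenever at most three prime factors of $n$ are at most $C$ (Theorem \ref{thm:cyclic}). The remaining prime factors are unrestricted in number and spacing.
\end{enumerate}

The first two results settle the order of magnitude of both invariants. We do not prove either exact conjecture in full.

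Besides Theorem \ref{thm:AD}, we use only standard estimates for primes. The first is the bound of Rosser and Schoenfeld \cite{RS},
\begin{equation}\label{eq:psi}
\ln\lcm(1,2,\dots,x)<1.04\,x\qquad(x\ge1).
\end{equation}
The others are the estimates of Mertens, $\prod_{p\le x}\frac p{p-1}\sim e^\gamma\ln x$ and $\sum_{p\le x}1/p\sim\ln\ln x$. The letters $p$ and $\ell$ always denote primes.

\section{Technical Overview.}

We first explain how a zero-sum problem becomes a covering problem, and then describe the folds.

\subsection{Cyclic Groups.}

A \emph{covering instance} is a finite multiset $A$ of positive integers, called periods. Its density is $\rho(A)=\sum_{a\in A}1/a$. We call $A$ \emph{schedulable} if one residue class can be chosen modulo each member of $A$ so that the classes cover $\mathbb{Z}$. This is pinwheel covering with exactly periodic jobs. The following connection is classical.

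\begin{lemma}\label{lem:orders}
The orders of the terms of a zero-sum free sequence over $C_n$ form an unschedulable instance.
\end{lemma}

\begin{proof}
Let the terms be $g_i\in\mathbb{Z}/n\mathbb{Z}$, and let $\chi_t(g)=e^{2\pi\sqrt{-1}\,tg/n}$. Suppose that the classes $t_i \bmod \ord(g_i)$ cover $\mathbb{Z}$. Then for every $t$ there is an $i$ with $\chi_t(g_i)=\chi_{t_i}(g_i)$. Thus every character annihilates $f=\prod_i(X^{g_i}-\chi_{t_i}(g_i))\in\mathbb{C}[C_n]$, so $f=0$. However, only the empty subsequence contributes to the coefficient of $X^0$ in $f$, so this coefficient is nonzero.
\end{proof}

We write $A\sqcup(a)$ for $A$ with the period $a$ added. The monotonicity and partitioning properties of \cite{Mishra} survive in this setting, with divisibility taking the place of size. Monotonicity says that a period may be replaced by any of its divisors. This leads to two folds.

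\begin{lemma}\label{lem:part}
If $A\sqcup(a)$ is schedulable, then so is $A\sqcup(pa,\dots,pa)$, with $p$ copies of $pa$.
\end{lemma}

\begin{proof}
A class modulo $a$ is the union of $p$ classes modulo $pa$.
\end{proof}

\begin{lemma}\label{lem:fold}
Suppose that $A$ contains $p$ exactly $p-b$ times, where $b\ge1$. Let $d_1,\dots,d_b$ be divisors of an integer $L$ coprime to $p$. If $A\sqcup(L)$ is schedulable, then so is $A\sqcup(pd_1,\dots,pd_b)$.
\end{lemma}

\begin{proof}
We may assume that the copies of $p$ in $A$ use distinct classes. Let $c_1,\dots,c_b$ be the other classes modulo $p$, and let $t$ be the class chosen for $L$. Give $pd_i$ the class that is $c_i$ modulo $p$ and $t$ modulo $d_i$. These classes, together with the copies of $p$, cover the class $t\bmod L$.
\end{proof}

Read in reverse, each lemma merges several periods into one and preserves unschedulability. In Section \ref{sec:cyclic} we fold an instance until no fold helps. We then show that an extremal instance cannot involve any large prime.

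\subsection{Higher Rank.}

The most direct fold in $C_n^r$ replaces $m$ elements by their sum, when that sum lies in the subgroup $mC_n^r\cong C_{n/m}^r$. This is the inductive method of zero-sum theory, shown in Algorithm \ref{alg:fold}. Each step is possible by Theorem \ref{thm:AD}, applied to $C_n^r/mC_n^r\cong C_m^r$. If the input is zero-sum free, then so is the output.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Fold operation for a divisor $m$ of $n$.}\label{alg:fold}
\KwIn{A sequence $S$ over $C_n^r$}
$T\gets$ the empty sequence\;
\While{$|S|\ge\alpha_r m$}{
Remove from $S$ some $m$ terms whose sum $g$ lies in $mC_n^r$\;
$T\gets T\sqcup(g)$\;
}
\Return{$T$}
\end{algorithm}

The loss of this fold must be exponential in $r$: no two distinct elements of $C_2^r$ have sum zero. We therefore develop an algebraic argument, in which the bundle of merged elements may vary from one point to another of the set being covered.

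Write $n=qm$ with $q\,\|\,n$. Each element of a sequence is given a coset in the character group of $C_m^r$. We show that any $r(q-1)+1$ elements whose cosets contain a character have the same effect, at that character, as a single element of $C_m^r$. It is therefore enough to cover each character about $rq$ times. A random choice of cosets achieves this with a loss governed by $r\ln m$, the logarithm of the number of characters.

The choice of $q$ is important. If $q$ is the largest prime power dividing $n$, then $m$ divides $\lcm(1,\dots,q)$. By \eqref{eq:psi}, the loss $r\ln m$ is then of no larger order than the required multiplicity $rq$. This is what removes the logarithm.

\section{A Linear Bound for the Davenport Constant.}\label{sec:dav}

Fix a prime $p$ and an algebraically closed field $F$ of characteristic $p$. Let $G=P\oplus H$, where $P=\bigoplus_j C_{Q_j}$ is a $p$-group and $p\nmid|H|$. Put $d^*(P)=\sum_j(Q_j-1)$. Let $\widehat H$ be the group of homomorphisms $H\to F^\times$; it has $|H|$ elements. We begin with the algebraic step.

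\begin{lemma}\label{lem:algfold}
Let $g_i=(u_i,h_i)$, for $1\le i\le c$, be a zero-sum free sequence over $G$. Suppose that $u_i\in w_iP$, where $w_i\in\{1,p,p^2,\dots\}$. Then for any $\zeta_1,\dots,\zeta_c\in F^\times$ there is a $\chi\in\widehat H$ with
\[
\sum_{i:\ \chi(h_i)=\zeta_i}w_i\le d^*(P).
\]
\end{lemma}

\begin{proof}
Let $f=\prod_i(X^{g_i}-\zeta_i)\in F[G]$. Since the sequence is zero-sum free, the coefficient of $X^0$ in $f$ is $\prod_i(-\zeta_i)$. Thus $f\ne0$.

For $\chi\in\widehat H$, define a ring homomorphism $\phi_\chi:F[G]\to F[P]$ by $X^{(u,h)}\mapsto\chi(h)X^u$. Since $|H|$ is invertible in $F$, Fourier inversion on $H$ recovers $f$ from the elements $\phi_\chi(f)$. Hence, for some $\chi$,
\begin{equation}\label{eq:nonzero}
\phi_\chi(f)=\prod_i\big(\chi(h_i)X^{u_i}-\zeta_i\big)\ne0 .
\end{equation}

Let $e_j$ generate $C_{Q_j}$, put $z_j=X^{e_j}-1$, and let $I$ be the ideal of $F[P]$ generated by the $z_j$. It contains $X^v-1$ for every $v\in P$. In characteristic $p$ we have $z_j^{Q_j}=0$, and so $I^{d^*(P)+1}=0$.

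Suppose that $\chi(h_i)=\zeta_i$, and write $u_i=w_iv_i$. The $i$th factor of \eqref{eq:nonzero} is then
\[
\zeta_i(X^{u_i}-1)=\zeta_i(X^{v_i}-1)^{w_i}\in I^{w_i}.
\]
Since the product is nonzero, these $w_i$ sum to at most $d^*(P)$.
\end{proof}

The last display resembles partitioning: one element is equivalent to $w_i$ elements of larger order. We next bound the density loss.

\begin{lemma}\label{lem:loss}
Let $h_1,\dots,h_c\in H$. Let $m_1,\dots,m_c$ be positive integers coprime to $p$ with $m_ih_i=0$, and let $s>0$. There are $\zeta_1,\dots,\zeta_c\in F^\times$ such that, for every $\chi\in\widehat H$,
\[
N_\chi:=\#\{i:\chi(h_i)=\zeta_i\}\ \ge\ \frac1s\Big((1-e^{-s})\sum_i\frac1{m_i}-\ln|H|\Big).
\]
\end{lemma}

\begin{proof}
The field $F$ contains exactly $m_i$ roots of $x^{m_i}=1$, and $\chi(h_i)$ is one of them. Choose each $\zeta_i$ independently and uniformly among these roots. For a fixed $\chi$, the events $\chi(h_i)=\zeta_i$ are independent and have probabilities $1/m_i$. Therefore,
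\[
\mathbb{E}\sum_\chi e^{-sN_\chi}=|H|\prod_i\Big(1-\frac{1-e^{-s}}{m_i}\Big)\le|H|\exp\Big(-(1-e^{-s})\sum_i\frac1{m_i}\Big).
\]
For some choice of the $\zeta_i$, the sum over $\chi$ is at most its expectation. Each of its terms then obeys the same bound, and we take logarithms.
\end{proof}

For $\lambda\ge0$, define the nondecreasing function
\[
\Phi(\lambda)=\inf_{s>0}\frac{s+\lambda}{1-e^{-s}}.
\]
Since $1/(1-e^{-s})\le1+1/s$, we have $\Phi(\lambda)\le(1+\sqrt\lambda)^2$. The choices $s=\ln3.2$ and $s=\ln6$ give
\begin{equation}\label{eq:Phi}
\Phi(1.04)<3.21,\qquad\Phi(3.29)<6.1 .
\end{equation}

\begin{theorem}\label{thm:dav}
Let $n\ge2$ and $r\ge1$. For every $q\,\|\,n$,
\begin{equation}\label{eq:main}
\Dav(C_n^r)\le rn\,\Phi\Big(\frac{\ln(n/q)}q\Big).
\end{equation}
In particular, $\Dav(C_n^r)<3.21\,rn$.
\end{theorem}

\begin{proof}
Put $m=n/q$, $P=C_q^r$ and $H=C_m^r$. Take a zero-sum free sequence of length $c=\Dav(C_n^r)-1$, and fix $s>0$. Choose the $\zeta_i$ by Lemma \ref{lem:loss}, with every $m_i=m$. By Lemma \ref{lem:algfold}, with every $w_i=1$, some $\chi$ has $N_\chi\le r(q-1)$. Hence
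\[
(1-e^{-s})\frac cm\le sr(q-1)+r\ln m .
\]
Since $s\ge1-e^{-s}$, this gives
\[
c+rm\le\frac{rm\,(sq+\ln m)}{1-e^{-s}}=rn\cdot\frac{s+(\ln m)/q}{1-e^{-s}}.
\]
Taking the infimum over $s$ proves \eqref{eq:main}.

Now let $q$ be the largest prime power dividing $n$. Then $n$ divides $\lcm(1,\dots,q)$, so $\ln n<1.04q$ by \eqref{eq:psi}. The last claim follows from \eqref{eq:Phi}.
\end{proof}

Combining this bound with Algorithm \ref{alg:fold} gives the conjectured leading constant in a wide range.

\begin{corollary}\label{cor:asym}
Let $q$ be the largest prime power dividing $n$. We have $\Dav(C_n^r)=(1+o(1))rn$ as $n\to\infty$ under either of the following conditions.
\begin{enumerate}
\item $\ln n=o(q)$, with $r$ arbitrary. This holds along a set of integers $n$ of natural density one.
\item $r\log2r=o(\log n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Fact \ref{fact:dav} gives the lower bound. Under the first condition, the upper bound is \eqref{eq:main}. It is standard that almost every $n$ has a prime factor greater than $(\ln n)^2$.

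Under the second condition, \eqref{eq:psi} gives $q\to\infty$ and $\ln\alpha_r=o(q)$. If $n/q\le\alpha_r$, then \eqref{eq:main} suffices. Otherwise, let $m_1$ be the least divisor of $n/q$ with $m_1\ge\alpha_r$. All prime factors of $n$ are at most $q$, so $m_1\le\alpha_rq$.

Apply Algorithm \ref{alg:fold} with $m=n/(qm_1)$. An input of length $m(\Dav(C_{qm_1}^r)+\alpha_r)$ produces at least $\Dav(C_{qm_1}^r)$ elements of a group isomorphic to $C_{qm_1}^r$. Such an input is not zero-sum free. Therefore,
\[
\Dav(C_n^r)\le m\big(\Dav(C_{qm_1}^r)+\alpha_r\big)\le rn\,\Phi\Big(\frac{\ln(\alpha_rq)}q\Big)+\frac nq=(1+o(1))rn .\qedhere
\]
\end{proof}

\section{An Order-Optimal Density Bound in Every Rank.}

For the cross number, we treat each element at the largest prime power dividing its own order. The losses at different prime powers must then be added up.

\begin{lemma}\label{lem:sum}
For a prime power $q=p^j$ dividing $n$, let $M_q$ be the largest divisor of $n$ that is coprime to $p$ and divides $\lcm(1,\dots,q)$. Then
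\[
\sum_{q}\frac{\ln M_q}q\le3.29\,\omega(n),
\]
where $q$ ranges over all prime powers greater than $1$ that divide $n$.
\end{lemma}

\begin{proof}
By \eqref{eq:psi}, each prime $q$ contributes at most $1.04$. For the other $q$ we use $M_q\le q^{\omega(n)}$. Their total contribution is at most $\omega(n)$ times
\[
\sum_p\sum_{j\ge2}\frac{j\ln p}{p^j}=\sum_p\frac{(2p-1)\ln p}{p(p-1)^2}.
\]
The terms with $p\le7$ sum to less than $1.78$. Each later term is at most $2.42(\ln p)/p^2$. Since these $p$ are odd, the later terms sum to at most $1.21\int_9^\infty x^{-2}\ln x\,dx<0.44$. The whole series is therefore less than $2.25$.
\end{proof}

\begin{theorem}\label{thm:cross}
For all $n\ge2$ and $r\ge1$, we have $\kk(C_n^r)\le6.1\,r\omega(n)$.
\end{theorem}

\begin{proof}
Let $S$ be zero-sum free, and fix $s>0$. Let $S_q$ consist of the terms for which $q$ is the largest prime power dividing the order. Since $0\notin S$, the $S_q$ partition $S$.

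Fix $Q=p^e\,\|\,n$, and put $P=C_Q^r$ and $H=C_{n/Q}^r$. Let $q=p^j$ with $1\le j\le e$. A term $(u,h)$ of $S_q$ has $u\in(Q/q)P$. Also, $h$ lies in the subgroup $H_q=\{x\in H:M_qx=0\}$, which has order $M_q^r$. Finally,
\[
\sum_{(u,h)\in S_q}\frac1{\ord(h)}=q\,\rho(S_q).
\]
Apply Lemma \ref{lem:loss} to $H_q$, taking the $m_i$ to be these orders. Every $\chi\in\widehat H$ restricts to a character of $H_q$. It therefore satisfies $\chi(h_i)=\zeta_i$ for at least
\[
\frac1s\big((1-e^{-s})\,q\,\rho(S_q)-r\ln M_q\big)
\]
terms of $S_q$. Do this for each $j$, and apply Lemma \ref{lem:algfold} to $S_p\sqcup\dots\sqcup S_{p^e}$, with weight $Q/q$ on $S_q$. As $d^*(P)<rQ$, we obtain
\[
\sum_{q\in\{p,\dots,p^e\}}\Big((1-e^{-s})\rho(S_q)-\frac{r\ln M_q}q\Big)\le sr .
\]
Summing over $p$ and using Lemma \ref{lem:sum} gives $(1-e^{-s})\rho(S)\le(s+3.29)\,r\omega(n)$. The theorem follows from \eqref{eq:Phi}.
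\end{proof}

\section{A Sharper Density Bound for Cyclic Groups.}\label{sec:cyclic}

For an unschedulable instance $A$ whose periods divide $n$, define its \emph{excess} by $\ex(A,n)=\rho(A)-\kappa(n)$. By Lemma \ref{lem:orders}, it suffices to bound the excess.

Fix an integer $n_0$. Consider all pairs $(A,n)$ in which $n\mid n_0$ and $A$ is an unschedulable instance with periods dividing $n$. There are finitely many, since a period $a$ occurs fewer than $a$ times. Choose a pair with the greatest excess, then with the least $n$, and then with the least sum of periods. We call such a pair \emph{extremal}. If $n=1$, then $A$ is empty and the excess is $0$. Until Theorem \ref{thm:cyclic}, assume that $(A,n)$ is extremal and $n>1$.

Call a period \emph{mixed} if it has at least two distinct prime factors, and let $A^\circ$ be the multiset of mixed periods in $A$. For $p^e\,\|\,n$, let $\pi_p$ be the density of the powers of $p$ in $A$, and put
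\[
\delta_p=1-p^{-e}-\pi_p,\qquad\Delta=\sum_{p\mid n}\delta_p .
\]
Then $\ex(A,n)=\rho(A^\circ)-\Delta$. For a prime power $q=p^j>1$ dividing $n$, define
\[
b(q)=\lfloor q\delta_p\rfloor+1,\qquad
\mu(q)=\begin{cases}b(p)-1&\text{if }j=1,\\ p-1&\text{if }j\ge2.\end{cases}
\]
For $d\mid n$, put $b(d)=\prod_{q\|d}b(q)$. We first record what folding tells us about $A$.

\begin{lemma}\label{lem:structure}
The following statements hold.
\begin{enumerate}
\item[(a)] For every nonempty set $R$ of primes dividing $n$, the mixed periods divisible by a prime in $R$ have density greater than $\sum_{p\in R}\delta_p$. In particular, $\rho(A^\circ)>\Delta$.
\item[(b)] A mixed period $d$ occurs at most $\mu(q)$ times, for each $q\,\|\,d$. Moreover, $\mu(p^j)\le p-1$.
\item[(c)] Suppose that $p\mid n$, $L\mid n$, $p\nmid L$ and $b(p)L\le p$. Then at most $\mu(p)$ members of $A$ have the form $pd$ with $1<d\mid L$.
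\item[(d)] For every $p\mid n$, we have $1/p\le\delta_p<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), delete all periods divisible by a prime in $R$, and remove these primes from $n$. This makes $n$ smaller, so it must strictly decrease the excess. That is the claimed inequality.

If $p\mid d$ and $d$ occurs $p$ times, Lemma \ref{lem:part} lets us replace these copies by $d/p$. The density is unchanged and the sum of periods decreases, which is impossible. So every multiple of $p$ occurs at most $p-1$ times.

Let $a_p$ be the multiplicity of $p$ itself. The higher powers of $p$ have total density at most $1/p-p^{-e}$. Hence $p-a_p-1\le p\delta_p<p-a_p$, which gives
\[
0\le\delta_p<1,\qquad b(p)=p-a_p .
\]
Suppose that $d$ is mixed, $p\,\|\,d$, and $d$ occurs $b(p)$ times. Lemma \ref{lem:fold} lets us replace these copies by $d/p$. The density does not decrease and the sum of periods does, which is again impossible. This proves (b).

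If (c) fails, Lemma \ref{lem:fold} lets us replace $b(p)$ such members by $L$. Their density is at most $b(p)/(2p)<1/L$, so the excess increases. This proves (c).

Finally, suppose that $\delta_p<1/p$. Then $a_p=p-1$ and $\mu(p)=0$. By (b), every mixed multiple of $p$ is divisible by $p^2$. By (a), these periods have density $\tau>\delta_p$, and so $e\ge2$. Form $A'$ by deleting the copies of $p$ and dividing all other multiples of $p$ by $p$.

A schedule for $A'$, transported by $t\mapsto pt$, would cover $p\mathbb{Z}$ using the periods of $A$ other than the copies of $p$. Those $p-1$ copies would cover the remaining integers. Thus $A'$ is unschedulable. In passing from $(A,n)$ to $(A',n/p)$, both $\tau$ and $\delta_p$ are multiplied by $p$. The excess therefore grows by $(p-1)(\tau-\delta_p)>0$. This contradiction proves (d).
\end{proof}

It follows that, for each $q=p^j>1$ dividing $n$,
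\begin{equation}\label{eq:basic}
2\le b(q)\le\min(q,\,2q\delta_p),\qquad
1\le\mu(p)\le p\delta_p,\qquad
\sum_{i\ge1}\frac{\mu(p^i)}{p^i}\le\frac{\mu(p)+1}p\le2\delta_p .
\end{equation}
Folding limits how often a period can repeat. A greedy argument limits the number of different periods.

\begin{lemma}\label{lem:greedy}
For every $N\mid n$, we have $\sum_{d\in A^\circ,\ d\mid N}1/b(d)\le\ln b(N)$.
\end{lemma}

\begin{proof}
For $p^e\,\|\,n$, identify the residue $\sum_{i<e}x_ip^i$ with the point $\sum_{i<e}x_ip^{-i-1}$ of $[0,1)$. Classes modulo $p^j$ correspond to aligned intervals of length $p^{-j}$. Place the intervals for the powers of $p$ in $A$ side by side, starting at the right end and taking the longest first. The uncovered points are those in $[0,\delta_p]$, and they meet exactly $b(p^j)$ classes modulo $p^j$.

Do this for every $p$. By the Chinese Remainder Theorem, the uncovered integers meet exactly $b(d)$ classes modulo each $d\mid n$. Start with the $b(N)$ classes that they meet modulo $N$. Each mixed $d\mid N$ in turn can cover at least a fraction $1/b(d)$ of the classes that remain. At least one class must survive, so $b(N)\exp(-\sum1/b(d))\ge1$.
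\end{proof}

The next two lemmas show that an extremal instance is confined to small primes.

\begin{lemma}\label{lem:Delta}
There is an absolute constant $\Delta_0\ge1$ such that $\Delta\le\Delta_0$.
\end{lemma}

\begin{lemma}\label{lem:primes}
There is an absolute constant $C$ such that $\rho(A^\circ)\le C$ and every prime factor of $n$ is at most $C$.
\end{lemma}

These are proved in Appendices \ref{app:Delta} and \ref{app:primes}. In each proof, we sort the mixed periods into classes and bound each class by folding or by Lemma \ref{lem:greedy}. The total then contradicts Lemma \ref{lem:structure}(a). The case of few primes is a direct calculation, given in Appendix \ref{app:three}.

\begin{lemma}\label{lem:three}
We have $\omega(n)\ge4$.
\end{lemma}

\begin{theorem}\label{thm:cyclic}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item Every instance of density greater than $\kappa(n)+C$ whose periods divide $n$ is schedulable. Hence $\kappa(n)\le\kk(C_n)\le\kappa(n)+C$.
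\item If at most three prime factors of $n$ are at most $C$, then density greater than $\kappa(n)$ suffices. Hence $\kk(C_n)=\kappa(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take an extremal pair $(A',n')$ for $n_0=n$. Its excess bounds that of every unschedulable instance with periods dividing $n$. If $n'=1$, this excess is $0$. Otherwise it is at most $C$ by Lemma \ref{lem:primes}. In that case, Lemmas \ref{lem:primes} and \ref{lem:three} also show that $n$ has at least four prime factors that are at most $C$. The statements about $\kk(C_n)$ follow from Lemma \ref{lem:orders} and Fact \ref{fact:cross}.
\end{proof}

\section{Conclusion.}

We have shown that the Davenport constant of $C_n^r$ has order $rn$ and that its cross number has order $r\omega(n)$. The upper bounds apply to every abelian group of exponent $n$ and rank at most $r$.

The exact values remain open. For the Davenport constant, our leading constant is furthest from $1$ when $n$ is close to $\lcm(1,\dots,q)$ and the rank is large. For cyclic groups, the cross number conjecture would follow from the next statement.

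\begin{conjecture}
Every instance of density greater than $\kappa(n)$ whose periods divide $n$ is schedulable.
\end{conjecture}

By Lemma \ref{lem:primes}, it suffices to prove this for integers $n$ built from a fixed finite set of primes. Our constant $C$ is far too large for a computer search. Sharper folds might bring it within reach of one, as happened for pinwheel covering.

\appendix

\section{Proof of Facts.}\label{app:facts}

\subsection{Proof of Fact \ref{fact:dav}.}

Take $n-1$ copies of each standard basis vector. This sequence is zero-sum free. \qed

\subsection{Proof of Fact \ref{fact:cross}.}

In $C_{p^e}$, take $p-1$ copies of each of $1,p,\dots,p^{e-1}$. These integers sum to $p^e-1$, so the sequence is zero-sum free. Its density is $1-p^{-e}$. Now decompose $C_n^r$ into cyclic groups of prime power order, and use this sequence in each summand. \qed

\section{Omitted Proofs in Section \ref{sec:cyclic}.}

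Sums over members of $A$ count multiplicity, and $q$ denotes a prime power greater than $1$ dividing $n$.

\subsection{Proof of Lemma \ref{lem:Delta}.}\label{app:Delta}

All asymptotic notation in this proof refers to $\Delta\to\infty$ and is uniform in the other parameters. For $q=p^j$ and for a mixed period $d$, put
\[
w(q)=\frac{\delta_p}{10j^2\ln b(q)},\qquad w(d)=\min_{q\|d}w(q).
\]
Call $d$ \emph{light} if $b(d)/d\le w(d)$, and \emph{heavy} otherwise.

For $x>0$, apply Lemma \ref{lem:greedy} with $N$ equal to the least common multiple of all $q$ with $w(q)\ge x$. This gives
\[
\sum_{d\in A^\circ,\ w(d)\ge x}\frac1{b(d)}\le\sum_{q:\ w(q)\ge x}\ln b(q).
\]
Integrating over $x$ shows that the light periods have density at most
\begin{equation}\label{eq:light}
\sum_{d\in A^\circ}\frac{w(d)}{b(d)}\le\sum_qw(q)\ln b(q)\le\frac\Delta{10}\sum_{j\ge1}\frac1{j^2}\le\frac\Delta6 .
\end{equation}

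A heavy period can be written as $d=qd'$, where $q=p^j\,\|\,d$ and $b(d)/d>w(q)$. By \eqref{eq:basic}, every prime $\ell\mid d'$ satisfies
\[
2\delta_\ell\ge\frac{b(d')}{d'}>\frac{w(q)}{2\delta_p}=\frac1{20j^2\ln b(q)}.
\]
Let $F_q$ be the set of primes $\ell\ne p$ dividing $n$ with $\delta_\ell>1/(40j^2\ln b(q))$. Its size $f_q$ satisfies
\begin{equation}\label{eq:fq}
f_q\le40j^2\Delta\ln b(q).
\end{equation}
Let $\Lambda_q$ be the sum of $1/d'$ over the members $qd'$ of $A$ in which $d'>1$ has all its prime factors in $F_q$. The heavy periods have density at most $\sum_q\Lambda_q/q$.

By Lemma \ref{lem:structure}(b), the multiplicity of such a period $qd'$ is at most the number of $t\in\{1,\dots,\mu(q)\}$ that are smaller than every prime factor of $d'$. Hence
\begin{equation}\label{eq:layers}
\Lambda_q\le\sum_{t=1}^{\mu(q)}\big(\Pi_q(t)-1\big),\qquad\text{where}\quad\Pi_q(t)=\prod_{\ell\in F_q,\ \ell>t}\frac\ell{\ell-1}.
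\end{equation}
For integers $x\ge t\ge1$, compare the primes of $F_q$ above $x$ with the integers $x+1,\dots,x+f_q$. The resulting product telescopes, so
\begin{equation}\label{eq:Pi}
\Pi_q(t)\le\Big(1+\frac{f_q}x\Big)\prod_{t<\ell\le x}\frac\ell{\ell-1}.
\end{equation}
Taking $x=t$ gives the first bound below. Taking $t=1$ and $x=f_q+2$, and using Mertens' estimate, gives the other two:
\begin{equation}\label{eq:two}
\Lambda_q\le f_q(1+\ln\mu(q)),\qquad\Pi_q(1)=O(\log(f_q+2)),\qquad\Lambda_q=O\big(\mu(q)\log(f_q+2)\big).
\end{equation}
Put $y=\lceil\Delta^{1.01}\rceil$. We consider four cases.

\medskip\noindent\textbf{Case 1}: $q=p^j$ with $j\ge2$.

Here $f_q\le40j^3\Delta\ln p$ and $\mu(q)<p$. By the first bound in \eqref{eq:two}, the primes $p>y$ contribute $O(\Delta\sum_{p>y}p^{-2}\log^2p)=o(1)$ to $\sum_q\Lambda_q/q$. By the last bound, the primes $p\le y$ contribute
\[
O\Big(\sum_{p\le y}\sum_{j\ge2}p^{1-j}\log(j\Delta)\Big)=O(\log^2\Delta).
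\]

\medskip\noindent\textbf{Case 2}: $q=p$ and $\mu(p)>y$.

By \eqref{eq:fq} and \eqref{eq:two}, we have $\Lambda_p=O(\Delta\log^2\mu(p))=o(\mu(p))$.

\medskip
In the last two cases, $q=p$ and $\mu(p)\le y$. Consequently $f_p=O(\Delta\log\Delta)$ and $\Pi_p(1)=O(\log\Delta)$.

\medskip\noindent\textbf{Case 3}: $\mu(p)\le y$ and $p\le e^{2y}$.

For $\Delta^{0.98}\le t\le y$, use \eqref{eq:Pi} with $x=y$. Mertens' estimate gives $\Pi_p(t)\le(1+o(1))\frac{1.01}{0.98}\le1.04$. By \eqref{eq:layers},
\[
\Lambda_p\le0.04\,\mu(p)+O(\Delta^{0.98}\log\Delta).
\]
Since $\sum_{p\le e^{2y}}1/p=O(\log\Delta)$, the error terms contribute $o(\Delta)$ to $\sum_p\Lambda_p/p$.

\medskip\noindent\textbf{Case 4}: $\mu(p)\le y$ and $p>e^{2y}$.

Let $L=\gcd(n,\lcm(1,\dots,y))$. Then $p\nmid L$, and $b(p)L\le p$ by \eqref{eq:psi}. By Lemma \ref{lem:structure}(c), the terms of $\Lambda_p$ with $d'\mid L$ sum to at most $\mu(p)/2$.

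Every other $d'$ is divisible by a power, greater than $y$, of some prime in $F_p$. The distinct such $d'$ have reciprocal sum at most $f_p\Pi_p(1)/y=o(1)$, and each occurs at most $\mu(p)$ times. Thus $\Lambda_p\le(\frac12+o(1))\mu(p)$.

\medskip
Since $\mu(p)/p\le\delta_p$, the four cases show that the heavy periods have density at most $(\frac12+o(1))\Delta$. With \eqref{eq:light}, this gives $\rho(A^\circ)\le(\frac23+o(1))\Delta$. For large $\Delta$, this contradicts Lemma \ref{lem:structure}(a). \qed

\subsection{Proof of Lemma \ref{lem:primes}.}\label{app:primes}

Put $B=2\Delta_0e^{2\Delta_0}$. By Lemma \ref{lem:structure}(d), Lemma \ref{lem:Delta} and \eqref{eq:basic},
\[
\sum_{p\mid n}\frac1p\le\Delta_0,\qquad\sum_{d\mid n}\frac1d\le e^{2\Delta_0}\le B,\qquad\sum_q\frac{\mu(q)}q\le2\Delta_0 .
\]
By Lemma \ref{lem:structure}(b), we get $\rho(A^\circ)\le\big(\sum_q\mu(q)/q\big)\big(\sum_{d\mid n}1/d\big)\le B$. Now fix $q$, and apply the same estimate using a prime power of the cofactor $d/q$. This shows that
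\begin{equation}\label{eq:incident}
\text{the mixed periods $d$ with $q\,\|\,d$ have density at most $B/q$.}
\end{equation}

Let $z_0$ be a sufficiently large integer depending only on $B$, and let $z_{i+1}=\lceil e^{2z_i}\rceil$. In this proof, $o(1)$ refers to $z_0\to\infty$. Among the first $\lceil10B\Delta_0\rceil$ intervals $(z_i,z_{i+1}]$ there is one, say $(z,Z]$, in which the prime factors of $n$ have reciprocal sum at most $1/(10B)$. Note that $Z$ is bounded by an absolute constant.

Let $R$ be the set of prime factors of $n$ greater than $Z$, and let $\Delta_R=\sum_{p\in R}\delta_p$. It remains to show that $R$ is empty, so suppose otherwise. We bound the density of the mixed periods $d$ that have a prime factor in $R$.

\medskip\noindent\textbf{Case 1}: $p^2\mid d$ for some $p\in R$.

By \eqref{eq:incident}, these have density at most $\sum_{p\in R}2B/p^2\le(2B/Z)\Delta_R=o(1)\Delta_R$.

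\medskip\noindent\textbf{Case 2}: $p\,\|\,d$ for some $p\in R$ with $\mu(p)\ge10B$.

By \eqref{eq:incident}, each such $p$ contributes at most $B/p\le\delta_p/10$. The total is at most $\Delta_R/10$.

\medskip\noindent\textbf{Case 3}: $p\,\|\,d$ for some $p\in R$, and $d/p$ is divisible by a prime in $(z,Z]$ or by a power $\ell^j>z$ with $j\ge2$.

The series $\sum_\ell\sum_{j\ge2}\ell^{-j}$ converges. Hence the possible values of $d/p$ have reciprocal sum at most $B(\frac1{10B}+o(1))$. Each occurs at most $\mu(p)$ times, so the total density is at most $(\frac1{10}+o(1))\Delta_R$.

\medskip
Let $L=\gcd(n,\lcm(1,\dots,z))$, and let $p_1<p_2<\cdots$ be the primes of $R$ with $\mu(p)<10B$. These satisfy $b(p)\le11B$. Every remaining period has the form $d=d_0d_1$, where $d_0\mid L$ and $d_1>1$ is a product of distinct primes $p_k$.

\medskip\noindent\textbf{Case 4}: $d_1$ is a single prime $p$.

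By \eqref{eq:psi}, we have $b(p)L\le11Be^{1.04z}\le Z<p$. By Lemma \ref{lem:structure}(c), the prime $p$ contributes at most $\mu(p)/(2p)$. The total is at most $\Delta_R/2$.

\medskip\noindent\textbf{Case 5}: $d_1$ has at least two prime factors.

If the largest is $p_k$, then $b(d)/d\le(11B)^2/(Zp_k)$. Let $x_k$ be the sum of $1/b(d)$ over the periods in this case whose largest prime is $p_k$. Lemma \ref{lem:greedy}, with $N=Lp_1\cdots p_k$, gives
\[
x_1+\dots+x_k\le1.04z+k\ln(11B)\le2zk .
\]
Since $1/p_k$ decreases with $k$, summation by parts gives $\sum_kx_k/p_k\le2z\sum_k1/p_k\le2z\Delta_R$. The density in this case is therefore at most $(11B)^2(2z/Z)\Delta_R=o(1)\Delta_R$.

\medskip
The five cases add up to at most $(0.7+o(1))\Delta_R$. This contradicts Lemma \ref{lem:structure}(a), so $R$ is empty. \qed

\subsection{Proof of Lemma \ref{lem:three}.}\label{app:three}

Suppose that $\omega(n)\le3$. We show that $\rho(A^\circ)\le\Delta$, contrary to Lemma \ref{lem:structure}(a). We use Lemma \ref{lem:structure}(b) and \eqref{eq:basic} throughout.

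If $n$ has one prime factor, then $A^\circ$ is empty. If it has two, say $p<\ell$, then $\rho(A^\circ)\le2\delta_p/(\ell-1)\le\delta_p$. So let its prime factors be $p<\ell<v$.

\medskip\noindent\textbf{Case 1}: $p\ge3$.

The mixed multiples of $p$ have density at most $2\delta_p(\frac54\cdot\frac76-1)\le\delta_p$. The other mixed periods have density at most $2\delta_\ell/(v-1)\le\delta_\ell$.

\medskip\noindent\textbf{Case 2}: $p=2$.

One copy of every possible mixed period has total density at most
\[
\frac1{\ell-1}+\frac1{v-1}+\frac2{(\ell-1)(v-1)}\le\frac1\ell+\frac1v+\frac16+\frac1{20}+\frac14=\frac12+\frac1\ell+\frac1v-\frac1{30}.
\]
On the other hand, $\Delta\ge\frac12+\mu(\ell)/\ell+\mu(v)/v$. Only odd periods can have further copies, and we bound the density of those copies in three subcases.

If $\mu(\ell)\ge2$, it is at most $\frac{\mu(\ell)}{\ell(v-1)}\le\frac{\mu(\ell)-1}\ell$. If $\mu(v)\ge2$, it is at most $\frac{\mu(v)}{v(\ell-1)}\le\frac{\mu(v)-1}v$. If $\mu(\ell)=\mu(v)=1$, only multiples of $\ell^2v^2$ can repeat, and the density is at most $\frac{\ell-2}{\ell(\ell-1)v(v-1)}\le\frac1{60}$. In each subcase $\rho(A^\circ)\le\Delta$. \qed

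\begin{thebibliography}{99}

\bibitem{AGP} W. R. Alford, A. Granville and C. Pomerance. There are infinitely many Carmichael numbers. \emph{Ann. of Math.} 139 (1994), 703--722.

\bibitem{AD} N. Alon and M. Dubiner. A lattice point problem and additive number theory. \emph{Combinatorica} 15 (1995), 301--309.

\bibitem{AFK} N. Alon, S. Friedland and G. Kalai. Regular subgraphs of almost regular graphs. \emph{J. Combin. Theory Ser. B} 37 (1984), 79--91.

\bibitem{CMGPT} M. N. Chintamani, B. K. Moriya, W. D. Gao, P. Paul and R. Thangadurai. New upper bounds for the Davenport and for the Erd\H{o}s--Ginzburg--Ziv constants. \emph{Arch. Math.} 98 (2012), 133--142.

\bibitem{EBK} P. van Emde Boas and D. Kruyswijk. A combinatorial problem on finite abelian groups III. Report ZW-1969-008, Mathematisch Centrum, Amsterdam, 1969.

\bibitem{GG} W. Gao and A. Geroldinger. Zero-sum problems in finite abelian groups: a survey. \emph{Expo. Math.} 24 (2006), 337--369.

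\bibitem{GSW} L. G\k{a}sieniec, B. Smith and S. Wild. Towards the 5/6-density conjecture of pinwheel scheduling. \emph{ALENEX} 2022, 91--103.

\bibitem{Ger} A. Geroldinger. The cross number of finite abelian groups. \emph{J. Number Theory} 48 (1994), 219--223.

\bibitem{GHK} A. Geroldinger and F. Halter-Koch. \emph{Non-Unique Factorizations: Algebraic, Combinatorial and Analytic Theory}. Chapman \& Hall/CRC, 2006.

\bibitem{GS} A. Geroldinger and R. Schneider. The cross number of finite abelian groups III. \emph{Discrete Math.} 150 (1996), 123--130.

\bibitem{Girard09} B. Girard. A new upper bound for the cross number of finite abelian groups. \emph{Israel J. Math.} 172 (2009), 253--278.

\bibitem{Girard18} B. Girard. An asymptotically tight bound for the Davenport constant. \emph{J. \'Ec. polytech. Math.} 5 (2018), 605--611.

\bibitem{Grinsztajn} M. Grinsztajn. Online note on the Davenport constant of $C_n^3$, 2026. (Attribution from memory; the result is not used here.)

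\bibitem{He} X. He. Cross number invariants of finite abelian groups. \emph{J. Number Theory} 136 (2014), 100--117.

\bibitem{Kawamura} A. Kawamura. Proof of the density threshold conjecture for pinwheel scheduling. \emph{STOC} 2024, 1816--1819.

\bibitem{KK} A. Kawamura and Y. Kobayashi. A computer-assisted proof of the optimal density bound for pinwheel covering. arXiv:2510.06533, 2025.

\bibitem{KZ} U. Krause and C. Zahlten. Arithmetic in Krull monoids and the cross number of divisor class groups. \emph{Mitt. Math. Ges. Hamburg} 12 (1991), 681--696.

\bibitem{Meshulam} R. Meshulam. An uncertainty inequality and zero subsums. \emph{Discrete Math.} 84 (1990), 197--200.

\bibitem{Mishra} A. Mishra. An optimal density bound for discretized point patrolling. arXiv preprint, October 2025.

\bibitem{Olson} J. E. Olson. A combinatorial problem on finite abelian groups, I and II. \emph{J. Number Theory} 1 (1969), 8--10 and 195--199.

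\bibitem{RS} J. B. Rosser and L. Schoenfeld. Approximate formulas for some functions of prime numbers. \emph{Illinois J. Math.} 6 (1962), 64--94.

\end{thebibliography}

\end{document}
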